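\documentclass[a4paper]{article}
\usepackage[fleqn]{amsmath}
\usepackage{amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Weight Two Cusp Forms and the Kodaira Dimension\\ of Moduli Spaces of Abelian Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Complex abelian surfaces with a polarization of type $(1,t)$ are classified by a threefold $\cA_t$, the quotient of the Siegel upper half--plane $\HH_2$ by the paramodular group $\Gamma_t$. This threefold is unirational for a number of small $t$ (see Gross and Popescu \cite{GP}), while Gritsenko \cite{Gr} showed that its geometric genus is positive with at most twenty exceptions. For a prime $p$, the space $\cA_{p^2}$ was shown to be of general type by O'Grady \cite{OG} when $p\ge 17$ and by Gritsenko and Sankaran \cite{GS} when $p\ge 11$. Sankaran \cite{Sa1} did the same for $\cA_p$ when $p\ge 173$.

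Erdenberger \cite{Er} proved that $\cA_p$ is of general type whenever $p\ge 37$ is prime and $\Gamma_p$ has a nonzero cusp form of weight $2$. His proof is the only one we know of (see also the account in \cite{Sa2}). It uses a toroidal compactification with a specially chosen fan, Brasch's classification of singularities, and Sankaran's estimate for the obstructions to extending pluricanonical forms, which is then compared with a dimension formula for cusp forms. We give a proof that needs none of these, by showing that the forms considered there always extend. The argument places no condition on the polarization, so it proves that $\cA_t$ is of general type for every $t$ for which a weight $2$ cusp form exists. This includes all $t>180$.

The proof rests on two observations about a weight $2$ cusp form $f_2$. First, it vanishes on the fixed surfaces of the involutions in $\Gamma_t$, because the modular curve $X(2)$ has genus $0$. Second, the monodromy around a divisor in a smooth model preserves, in suitable coordinates, one of the differential forms
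\[
 f_2,\qquad f_2\,d\tau_1,\qquad f_2\,dz_1\wedge dz_3,
\]
according as we are above a corank $2$ boundary point, a corank $1$ boundary point or an interior point. A single--valued form that tends to zero vanishes to order at least one, and this cancels the logarithmic pole of the volume form.

Several ingredients come from earlier work. Multiplying by powers of a cusp form of low weight goes back to Freitag \cite{Fr} and Gritsenko, and we use the same products as \cite{GS,Sa1,Er}. The closest general result is the criterion of Gritsenko, Hulek and Sankaran \cite[Theorem~1.1]{GHS1} (see also \cite{Ma}), which uses a low weight cusp form vanishing on the ramification divisor. That criterion requires dimension at least $9$, since it depends on a compactification with canonical singularities. Restriction to the diagonal is a classical way to prove vanishing, and the vanishing of certain lifted forms on Humbert surfaces is noted in \cite[Remark~1.7]{GH}. Testing regularity on punctured polydiscs is the method of Freitag and Pommerening \cite{FP}, and the fractional exponents in Section~\ref{sec:int} are those of the Reid--Tai criterion \cite{Ta}.

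Section~\ref{sec:prelim} introduces the forms to be extended. In Section~\ref{sec:sat} we recall the Satake compactification and reduce the extension problem to a growth estimate. This estimate is proved above the boundary in Section~\ref{sec:bd} and above the interior in Section~\ref{sec:int}. The main theorem follows in Section~\ref{sec:concl}.

\section{Preliminaries}\label{sec:prelim}

We write $\HH_1$ for the upper half--plane, $\Delta$ for the unit disc, and $\HH_2$ for the set of complex matrices
$\tau=\left(\begin{smallmatrix}\tau_1&\tau_2\\ \tau_2&\tau_3\end{smallmatrix}\right)$
with positive definite imaginary part. For
$M=\left(\begin{smallmatrix}A&B\\ C&D\end{smallmatrix}\right)\in\Sp(4,\RR)$
and a function $f$ on $\HH_2$ put
\[
 M\tau=(A\tau+B)(C\tau+D)^{-1},\qquad (f|_kM)(\tau)=\det(C\tau+D)^{-k}f(M\tau).
\]
The form $\omega=d\tau_1\wedge d\tau_2\wedge d\tau_3$ satisfies $M^*\omega=\det(C\tau+D)^{-3}\omega$.

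For a positive integer $t$ we have $\cA_t=\HH_2/\Gamma_t$, where
\[
 \Gamma_t=\Sp(4,\QQ)\cap
 \begin{pmatrix}
 \ZZ&\ZZ&\ZZ&t\ZZ\\
 t\ZZ&\ZZ&t\ZZ&t\ZZ\\
 \ZZ&\ZZ&\ZZ&t\ZZ\\
 \ZZ&\frac1t\ZZ&\ZZ&\ZZ
 \end{pmatrix}.
\]
The conditions on the entries say that the matrix preserves the lattice of column vectors $\ZZ\oplus t\ZZ\oplus\ZZ\oplus\ZZ$ and its symplectic dual $\ZZ^3\oplus\frac1t\ZZ$. For a symplectic matrix the first property implies the second, so $\Gamma_t$ is the stabilizer of a lattice. This is all we need to know about it. From now on $\Lambda\subset\QQ^4$ is any lattice of rank $4$, and
\[
 \Gamma=\{M\in\Sp(4,\QQ)\,;\ M\Lambda=\Lambda\},\qquad \cA=\HH_2/\Gamma.
\]
Conjugation by $M\in\Sp(4,\QQ)$ replaces $\Lambda$ by $M\Lambda$, and $f\mapsto f|_kM^{-1}$ carries modular forms and cusp forms to those of the new group. All modular forms have trivial character.

Let $f_2$ be a nonzero cusp form of weight $2$ for $\Gamma$, and let $g$ be any modular form of weight $n\ge1$ for $\Gamma$. Then
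\[
 \eta=f_2^{\,n}g\;\omega^{\otimes n}=g\,(f_2\,\omega)^{\otimes n}
\]
is $\Gamma$--invariant. It descends to a holomorphic $n$--canonical form on the smooth Zariski open set $\cA^\circ\subset\cA$ which is the image of the points with stabilizer $\{\pm\one\}$. We will show that $\eta$ extends to a smooth projective model.

The existence of $f_2$ is a hypothesis of the main theorem. The following known cases are used only in Corollary~\ref{cor:list}.

\begin{Prop}\label{prop:exist}
The group $\Gamma_t$ has a nonzero cusp form of weight $2$ in the following cases:
\begin{enumerate}
\item $t=pm^2$, where $m\ge1$ and $p$ is a prime with $p>71$ or $p\in\{37,43,53,61,67\}$;
\item $t>180$.
\end{enumerate}
\end{Prop}

\begin{proof}
A nonzero Jacobi cusp form of weight $2$ and index $t$ lifts to a nonzero cusp form of weight $2$ for $\Gamma_t$ (\cite[Theorem~3]{Gr}; see also \cite[(1.9)]{GH}). For prime index $p$, the dimension of the space of these Jacobi forms is the genus of $X_0(p)^+$ by \cite[Theorem~5]{SZ}, as explained in \cite{Sa2}. This genus is zero exactly for $p\le31$ and $p=41,47,59,71$ \cite{Ogg}. If $\phi(\tau,z)$ is a Jacobi cusp form of index $p$, then $\phi(\tau,mz)$ is one of index $pm^2$. For every index $t>180$ the space is nonzero by the dimension formula of \cite{SZ}, as recorded in the proof of \cite[Proposition~3.1]{GHS2}.
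\end{proof}

\section{Satake compactification of $\cA$}\label{sec:sat}

Let $\HH_2^*$ be the union of $\HH_2$ and its rational boundary components, with the Satake topology. The group $\Sp(4,\QQ)$ acts on it by homeomorphisms. The boundary components correspond equivariantly to the isotropic lines and planes in $\QQ^4$. Hence every boundary point is equivalent under $\Sp(4,\QQ)$ to a point of one of two standard components: the corank $1$ component of the line $\ell=\QQ e_2$, which is a copy of $\HH_1$ at $\tau_3=i\infty$, and the corank $2$ component of the plane $h=\QQ e_1+\QQ e_2$, which is a point.

We use the following classical facts (see \cite[\S\S4, 8, 10]{BB} and \cite[Kapitel~II]{Fr}).
\begin{enumerate}
\item[(S1)] The quotient $\cA^*=\HH_2^*/\Gamma$ is a normal projective variety containing $\cA$ as a dense Zariski open set. For some $n\ge1$ the modular forms of weight $n$ embed it in projective space.
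\item[(S2)] Let $y\in\HH_2^*$ have stabilizer $\Gamma_y$. Then $y$ has a basis of open $\Gamma_y$--invariant neighborhoods $W$ such that $MW\cap W=\emptyset$ for $M\in\Gamma\setminus\Gamma_y$.
\item[(S3)] As $\tau\in\HH_2$ tends to a point of a standard component, every modular form stays bounded and every cusp form tends to $0$. For the component of $\ell$, the entry $\tau_1$ converges in $\HH_1$.
\end{enumerate}

Let $\pi:X\to\cA^*$ be any projective resolution of singularities which is an isomorphism over $\cA^\circ$. Holomorphic sections of a line bundle on $X$ extend across analytic sets of codimension at least $2$. It is therefore enough to extend $\eta$ on charts $\Delta^3\subset X$, with coordinates $(q,w)=(q,w_1,w_2)$, in which $\cA^\circ$ is the set $q\ne0$. On such a chart write
\begin{equation}\label{eq:H}
 \eta=H(q,w)\,(dq\wedge dw_1\wedge dw_2)^{\otimes n}.
\end{equation}

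Put $q=e^{2\pi is}$ with $s\in\HH_1$. The map $\HH_2\to\cA$ is a Galois covering over $\cA^\circ$, and $\HH_1\times\Delta^2$ is simply connected. So the chart lifts to a holomorphic map $\varphi$, and there is a monodromy element $\gamma\in\Gamma$:
\[
 \varphi:\HH_1\times\Delta^2\to\HH_2,\qquad \varphi(s+1,w)=\gamma\,\varphi(s,w).
\]
Fix a point $w^0\in\Delta^2$ and write $r=\Im s$.

\begin{Lem}\label{lem:limit}
As $r\to\infty$, the point $\varphi(s,w^0)$ converges to a point $y\in\HH_2^*$ with $\gamma y=y$.
\end{Lem}

\begin{proof}
Choose $y$ above $\pi(0,w^0)$ and $W$ as in (S2). For large $R$, the map $\varphi(\cdot,w^0)$ sends the half--plane $r>R$ into $\Gamma W$, which is a disjoint union of translates of $W$. By connectedness the image lies in one translate. After translating $y$ and $W$ we may assume that it lies in $W$. Then $\gamma W$ meets $W$, so $\gamma y=y$. If $W'\subset W$ is a smaller neighborhood as in (S2), then for large $r$ the point $\varphi(s,w^0)$ lies in $\Gamma W'\cap W=W'$.
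\end{proof}

Let $\theta$ be a holomorphic function or differential form on $\HH_2$. Expand $\varphi^*\theta$ in the wedge products of $ds,dw_1,dw_2$, and let $\|\theta\|$ be the sum of the absolute values of the coefficients at $(s,w^0)$. Then $\|\theta\wedge\theta'\|\le\|\theta\|\,\|\theta'\|$. All limits and estimates below are for $r\to\infty$, uniformly in $0\le\Re s\le1$, with constants that may depend on $w^0$.

\begin{Lem}\label{lem:est}
The following estimates hold.
\begin{enumerate}
\item[(a)] If $\gamma^*\theta=\theta$ and $\|\theta\|\to0$, then $\|\theta\|=O(|q|)$.
\item[(b)] We have $\|d\tau_j\|=O(r)$ for $j=1,2,3$. If $\tau_1(\varphi(s,w^0))$ stays bounded, then $\|d\tau_1\|=O(1)$.
\item[(c)] Let $u$ be a bounded holomorphic function on $\HH_2$ with $\gamma^*u=e^{2\pi ia}u$, where $0\le a<1$. Then $u\circ\varphi=e^{2\pi ias}\,\tilde u(q,w)$ with $\tilde u$ holomorphic on $\Delta^3$. In particular $\|du\|=O(|q|^a)$.
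\end{enumerate}
\end{Lem}

\begin{proof}
(a) The coefficients of $\varphi^*\theta$ have period $1$ in $s$. At $w=w^0$ they are thus holomorphic functions of $q$ on the punctured disc which tend to $0$ at the origin.

(b) Let $v$ be the composite of $\varphi$ with one of $\tau_1$, $\tau_3$ and $\tau_1+2\tau_2+\tau_3$. It takes values in $\HH_1$, so the Schwarz--Pick lemma in each variable gives
\[
 \Big|\frac{\partial v}{\partial s}\Big|\le\frac{\Im v}{r},\qquad
 \Big|\frac{\partial v}{\partial w_j}\Big|\le\frac{2\Im v}{1-|w_j|^2}.
\]
Hence the coefficients of $dv$ are $O(\Im v)$. The first inequality also shows that $(\Im v)/r$ is nonincreasing in $r$, so $\Im v=O(r)$. Both claims follow.

(c) The function $\tilde u=e^{-2\pi ias}(u\circ\varphi)$ has period $1$ in $s$, so it is a holomorphic function of $(q,w)$ for $q\ne0$. It is bounded by a constant times $|q|^{-a}$. Since $a<1$, it extends across $q=0$. Differentiating $e^{2\pi ias}\tilde u$ gives the last claim.
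\end{proof}

In the next two sections we prove that
\begin{equation}\label{eq:goal}
 \|g\|\,\|f_2\,\omega\|^n=O\big(|q|^n r^{3n}\big).
\end{equation}
The left side is the absolute value of the coefficient of $\varphi^*\eta$. It does not change if we replace $\varphi,\gamma,y,f_2,g$ by
\[
 M\varphi,\quad M\gamma M^{-1},\quad My,\quad f_2|_2M^{-1},\quad g|_nM^{-1}.
\]
We call this \emph{moving by $M$}. We take $M\in\Sp(4,\QQ)$ if $y$ is a boundary point, and allow $M\in\Sp(4,\RR)$ if $y\in\HH_2$.

\section{Extension to the boundary}\label{sec:bd}

\begin{Prop}\label{prop:bd}
If $y\notin\HH_2$, then \eqref{eq:goal} holds.
\end{Prop}

\begin{proof}
After moving by a rational matrix, $y$ lies in a standard component. By (S3) we have $\|g\|=O(1)$ and $\|f_2\|\to0$. It remains to show that $\|f_2\,\omega\|=O(|q|r^3)$.

Suppose that $y$ is the corank $2$ point. Then $\gamma$ preserves $h$, so its blocks satisfy $C=0$ and $D={}^t\!A^{-1}$. Since $A$ is an automorphism of the lattice $\Lambda\cap h$, we have $\det D=\pm1$. Therefore $\gamma^*f_2=f_2$, and Lemma~\ref{lem:est}(a) gives $\|f_2\|=O(|q|)$. By Lemma~\ref{lem:est}(b) we have $\|\omega\|=O(r^3)$, and the claim follows.

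Suppose that $y$ lies in the corank $1$ component. Then $\gamma$ preserves $\ell$, $\ell^\perp$ and the lattice $\Lambda\cap\ell$, so
\[
 \gamma=\begin{pmatrix}
 a&0&b&\ast\\
 \ast&\varepsilon&\ast&\ast\\
 c&0&d&\ast\\
 0&0&0&\varepsilon
 \end{pmatrix},\qquad ad-bc=1,\quad \varepsilon=\pm1.
\]
This matrix sends $\tau_1$ to $(a\tau_1+b)/(c\tau_1+d)$ and has $\det(C\tau+D)=\varepsilon(c\tau_1+d)$. Hence
\[
 \gamma^*f_2=(c\tau_1+d)^2f_2,\qquad \gamma^*d\tau_1=(c\tau_1+d)^{-2}d\tau_1,
\]
and $\theta=f_2\,d\tau_1$ is $\gamma$--invariant. By (S3) and Lemma~\ref{lem:est}(b) we have $\|d\tau_1\|=O(1)$, so $\|\theta\|\to0$. Lemma~\ref{lem:est}(a) and (b) now give
\[
 \|f_2\,\omega\|\le\|\theta\|\,\|d\tau_2\|\,\|d\tau_3\|=O(|q|r^2),
\]
which proves the claim in this case as well.
\end{proof}

\section{Singularities in the interior}\label{sec:int}

We treat the branch divisors and the singular points of $\cA$ together. The only elements of finite order that need a separate argument are the involutions.

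\begin{Lem}\label{lem:inv}
Let $\sigma\in\Gamma$ satisfy $\sigma^2=\one$ and $\sigma\ne\pm\one$. Then $f_2$ vanishes at every fixed point of $\sigma$ in $\HH_2$.
\end{Lem}

\begin{proof}
The eigenspaces $V_+$ and $V_-$ of $\sigma$ are nonzero, orthogonal to each other, and span $\QQ^4$. So both are symplectic planes. After conjugating by a rational matrix we may assume that $\sigma=\diag(1,-1,1,-1)$. Its fixed points are then the diagonal matrices $\diag(\tau_1,\tau_3)$.

Regard $\SL(V_+)=\SL(2,\QQ)$ as the subgroup of $\Sp(4,\QQ)$ acting trivially on $V_-$. On diagonal matrices it fixes $\tau_3$ and acts on $\tau_1$ in the usual way, with the usual automorphy factor. Put $\Lambda_+=\Lambda\cap V_+$ and
\[
 G=\{N\in\SL(V_+)\,;\ (N-\one)\Lambda_+\subset2\Lambda_+\}.
\]
An oriented basis of $\Lambda_+$ conjugates $G$ to the principal congruence subgroup of level $2$ in $\SL(2,\ZZ)$. For $N\in G$ and $v\in\Lambda$ we have $v+\sigma v\in\Lambda_+$, and so
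\[
 Nv-v=\tfrac12(N-\one)(v+\sigma v)\in\Lambda_+.
\]
Thus $G\subset\Gamma$.

It follows that for fixed $\tau_3$ the function $\tau_1\mapsto f_2(\diag(\tau_1,\tau_3))$ transforms with weight $2$ under $G$. It vanishes at all cusps, because for every $N\in\SL(2,\QQ)$ the cusp form $f_2|_2N$ tends to $0$ as $\Im\tau_1\to\infty$. It therefore defines a holomorphic differential on $X(2)\cong\mathbb{P}^1$, and must be zero.
\end{proof}

\begin{Prop}\label{prop:int}
If $y\in\HH_2$, then \eqref{eq:goal} holds.
\end{Prop}

\begin{proof}
After moving by a real matrix we have $y=i\one$. The stabilizer of this point in $\Sp(4,\RR)$ is isomorphic to $\mathrm{U}(2)$ by
$\left(\begin{smallmatrix}A&B\\ -B&A\end{smallmatrix}\right)\mapsto U=A+iB$.
Moving once more, by an element of this stabilizer, we may assume that $\gamma$ corresponds to $U=\diag(\alpha,\beta)$. Clearly $\|g\|=O(1)$, so it suffices to show that $\|f_2\,\omega\|=O(|q|)$.

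We pass to the bounded realization of $\HH_2$ by putting
\[
 z=\begin{pmatrix}z_1&z_2\\ z_2&z_3\end{pmatrix}=(\tau-i\one)(\tau+i\one)^{-1},
 \qquad F=\det(\tau+i\one)^2f_2.
\]
The $z_j$ are bounded holomorphic coordinates on $\HH_2$. From the identities
\begin{align*}
 \gamma\tau-i\one&=U(\tau-i\one)(A-B\tau)^{-1},\\
 \gamma\tau+i\one&=\overline U(\tau+i\one)(A-B\tau)^{-1}
\end{align*}
we obtain
\[
 \gamma^*(z_1,z_2,z_3)=(\alpha^2z_1,\ \alpha\beta z_2,\ \beta^2z_3),\qquad
 \gamma^*F=(\alpha\beta)^{-2}F.
\]
Hence $\theta=F\,dz_1\wedge dz_3$ is $\gamma$--invariant. The form $f_2\,\omega$ is $\theta\wedge dz_2$ times a holomorphic function, which is bounded near $y$. So we have to show that $\|\theta\wedge dz_2\|=O(|q|)$. Note that $\|F\|\to|F(y)|$, and that $\|dz_j\|=O(1)$ for all $j$ by Lemma~\ref{lem:est}(c).

If $\gamma=\pm\one$, then by Lemma~\ref{lem:est}(c) the functions $z_j\circ\varphi$ are holomorphic on $\Delta^3$. The pullback of $dz_1\wedge dz_2\wedge dz_3$ is then a holomorphic multiple of $dq\wedge dw_1\wedge dw_2$. The claim follows from $dq=2\pi iq\,ds$.

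Now let $\gamma\ne\pm\one$. By Lemma~\ref{lem:est}(a) it is enough to show that $\|\theta\|\to0$. For this we need only one of the three bounded quantities $\|dz_1\|$, $\|dz_3\|$, $\|F\|$ to tend to $0$. If $\alpha^2\ne1$ or $\beta^2\ne1$, then the first or the second does, by Lemma~\ref{lem:est}(c). Otherwise $\gamma^2=\one$. Then Lemma~\ref{lem:inv}, applied before moving, shows that $f_2$ vanishes at $y$. Moving preserves this property, so $\|F\|\to0$.
\end{proof}

\section{Conclusions}\label{sec:concl}

The two propositions yield the main theorem. Its case $t=p\ge37$ prime is the theorem of Erdenberger \cite{Er}.

\begin{Thm}\label{thm:main}
Let $t$ be a positive integer. If $\Gamma_t$ has a nonzero cusp form of weight $2$, then $\cA_t$ is of general type.
\end{Thm}

\begin{proof}
Take $\Gamma=\Gamma_t$. Let $f_2$ be such a cusp form and $g$ a modular form of weight $n$, and write $\eta=f_2^{\,n}g\,\omega^{\otimes n}$ in a chart as in \eqref{eq:H}. Since $dq=2\pi iq\,ds$, Propositions~\ref{prop:bd} and \ref{prop:int} give, for every $w^0\in\Delta^2$,
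\[
 |H(q,w^0)|=(2\pi|q|)^{-n}\,\|g\|\,\|f_2\,\omega\|^n=O\big((\log|q|^{-1})^{3n}\big).
\]
So the singularity of $H(\cdot,w^0)$ at $q=0$ is removable. As $w^0$ is arbitrary, the Laurent expansion of $H$ in $q$ has no negative terms, and $H$ is holomorphic on $\Delta^3$. Thus $\eta\in H^0(X,nK_X)$.

Now take $n$ as in (S1) and let $g$ run through a basis of the modular forms of weight $n$. The ratios of the resulting sections of $nK_X$ are the ratios of the basis elements. These sections therefore map $X$ birationally onto $\cA^*$, and $X$ is of general type.
\end{proof}

Together with Proposition~\ref{prop:exist} this gives the following list. The first part contains the corollaries drawn in \cite{Er}.

\begin{Cor}\label{cor:list}
The following spaces are of general type:
\begin{enumerate}
\item $\cA_p$, and more generally $\cA_{pm^2}$ with $m\ge1$, for every prime $p>71$ and for $p=37,43,53,61,67$;
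\item $\cA_t$ for every $t>180$.
\end{enumerate}
\end{Cor}

Only Lemma~\ref{lem:inv} used that $\Gamma$ is the full stabilizer of a lattice. The same proof therefore applies to any arithmetic subgroup of $\Sp(4,\QQ)$ containing $-\one$, provided that it has a nonzero weight $2$ cusp form vanishing on the fixed surfaces of its noncentral involutions. The method gives no information about those $\cA_t$ for which $\Gamma_t$ has no cusp form of weight $2$.

\end{document}
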